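\documentclass{amsart}
\usepackage{amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{convention}{Convention}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Hy}{\mathbb H}
\newcommand{\BB}{\mathcal B}
\newcommand{\LS}{\mathbf K}
\newcommand{\RLS}{\mathbf L}
\newcommand{\scrH}{\mathscr H}
\DeclareMathOperator{\HD}{HD}
\DeclareMathOperator{\TD}{TD}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Isom}{Isom}

\begin{document}
\title{Dimension rigidity for finitely generated Kleinian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

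\begin{abstract}
Let $G$ be a Kleinian group with Poincar\'e exponent $\delta$ whose limit set has topological dimension $k$. Das, Simmons, and Urba\'nski ('17) proved that either $\delta>k$ or the limit set is a round sphere, provided that the nonradial limit points have zero $\delta$-dimensional Hausdorff measure. They asked whether finite generation can take the place of this proviso. We show that it can when $k\leq2$, in every ambient dimension, and that it cannot for any $k\geq3$.

The positive half follows from a higher-dimensional form of the Ahlfors measure conjecture: the proviso holds for every finitely generated Kleinian group with $\delta\leq2$. The proof is a count of von Neumann dimensions and uses no three-dimensional topology.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Dimension rigidity goes back to R.~Bowen \cite{Bowen}, who showed in 1979 that a quasi-Fuchsian deformation of a closed surface group either keeps the limit set round or raises its Hausdorff dimension above $1$. In the plane, the same phenomenon holds for all finitely generated groups. We write $\HD$ and $\TD$ for Hausdorff and topological dimension. The limit set, the radial limit set, and the Poincar\'e exponent of a Kleinian group are denoted by $\LS$, $\RLS$, and $\delta$; recall that $\delta=\HD(\RLS)$ \cite{BJ}.

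\begin{theorem}[{\cite[Corollary 1.8]{BJ}}]\label{thmBJ}
If a finitely generated Kleinian group acts on $\widehat{\mathbb C}$ and $\TD(\LS)\geq1$, then either $\HD(\LS)>1$ or $\LS$ is a generalized circle.
\end{theorem}

In higher dimensions, M.~Kapovich \cite[Theorem 1.3]{Kapovich} proved that a geometrically finite group with $\HD(\LS)=\TD(\LS)$ has a round limit set. T.~Das, D.~Simmons, and M.~Urba\'nski replaced geometrical finiteness by a measure-theoretic condition. For Kleinian groups in finite dimensions, their main theorem reads as follows.

\begin{theorem}[{\cite[\S2]{DSU}}; cf.\ Theorems \ref{thm2} and \ref{thm3} below]\label{thmDSU}
Let $G$ be a Kleinian group such that
\begin{equation}\label{hyp}
\scrH^\delta(\LS\setminus\RLS)=0,
\end{equation}
and let $k=\TD(\LS)$. Then either $\delta>k$, or $\LS$ is a generalized $k$-sphere.
\end{theorem}

Infinitely generated examples show that \eqref{hyp} cannot simply be dropped. It is asked in \cite[\S2]{DSU} whether it can be replaced by finite generation. The closest recent result that we know of is due to B.~Liu and S.~Wang \cite{LiuWang}, who prove that finitely generated torsion-free groups with $\delta<1$ are geometrically finite and free. For the companion question about Julia sets, see \cite{GaoXu}.

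The question is hard already for $k=2$. For a finitely generated group acting on $\widehat{\mathbb C}$ with $\delta=2$, the identity \eqref{hyp} contains the Ahlfors measure conjecture. That conjecture was settled by R.\,D.~Canary \cite{Canary} together with the tameness theorem of I.~Agol \cite{AgolTame} and D.~Calegari and D.~Gabai \cite{CG}, and tameness fails in higher dimensions.

In this paper we answer the question for every $k$. As in the finiteness theorems of Ahlfors \cite{Ahlfors} and Sullivan \cite{Sullivan81}, we compare a space whose dimension is bounded by the number of generators with a large supply of functions coming from the limit set. Here the dimension is that of Murray and von Neumann; V.\,F.\,R.~Jones \cite{Jones} used it in a related way to study functions vanishing on a Fuchsian orbit. Groups of divergence type with $\delta=2$ need a further construction, which lowers an energy at each return to the orbit and is similar in spirit to the work of S.~Keith and T.~Laakso \cite{KL} on conformal dimension. Our counterexamples for $k\geq3$ are built with the algebraic fibering methods of \cite{JNW,BM,IMM,Kielak}.

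\section{Statement of results}

\begin{convention}
A \emph{Kleinian group} is a nonelementary discrete group of M\"obius transformations of $\widehat{\R}^d$, where $d<\infty$. It also acts on the hyperbolic space $\Hy=\Hy^{d+1}$, whose metric is denoted $\dist$. A \emph{generalized $k$-sphere} is a round $k$-sphere or a $k$-plane together with $\infty$. The $s$-dimensional Hausdorff measure is $\scrH^s$, and $\|\mu\|$ is the total mass of a measure $\mu$.
\end{convention}

\begin{convention}
We write $A\lesssim B$ if $A\leq CB$, and $A\asymp B$ if $A\lesssim B\lesssim A$. The constant $C$ may depend on the group and on objects fixed throughout a proof, but never on the variable points or on the time $t$.
\end{convention}

\begin{theorem}\label{thm1}
Let $G$ be a finitely generated Kleinian group, in any dimension, with $\delta\leq2$. Then $\scrH^\delta(\LS\setminus\RLS)=0$. In particular, $\HD(\LS)=\delta$.
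\end{theorem}

\begin{theorem}\label{thm2}
Let $G$ be a finitely generated Kleinian group, in any dimension, with $k=\TD(\LS)\leq2$. Then either $\delta>k$, or $\LS$ is a generalized $k$-sphere.
\end{theorem}

\begin{theorem}\label{thm3}
For every $k\geq3$ there is a finitely generated Kleinian group acting on $\widehat\R^{k+1}$ such that
\[
\delta=\HD(\LS)=\TD(\LS)=k,\qquad \scrH^k(\LS)<\infty,
\]
and $\LS$ is not a generalized sphere.
\end{theorem}

Theorem \ref{thm2} follows from Theorem \ref{thm1}: if $\delta\leq k\leq2$, then \eqref{hyp} holds and Theorem \ref{thmDSU} applies. Next, if $k=d$, then $\LS$ has interior points and is therefore the whole sphere. Since a group acting on $\widehat\R^4$ also acts on $\widehat\R^d$ for all $d\geq4$, we obtain:

\begin{corollary}
The dichotomy of Theorem \ref{thmDSU} holds for all finitely generated Kleinian groups acting on $\widehat\R^d$ if and only if $d\leq3$.
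\end{corollary}

\begin{remark}
For $d=2$, Theorem \ref{thm1} is a known consequence of tameness, and only the proof is new. It shows that a limit set of positive area has a radial part of positive area, which then has full area by \cite{Sullivan81}. This is the Ahlfors conjecture.
\end{remark}

{\bf What remains open.} We do not decide whether \eqref{hyp} holds for finitely generated groups with $2<\delta<3$. The groups of Theorem \ref{thm3} have disconnected limit sets, and we do not claim that they are finitely presented.

\section{A general finiteness theorem}\label{secgeneral}

This section isolates the only use of finite generation, apart from Selberg's lemma. Passing to a subgroup of finite index changes none of $\LS$, $\RLS$, $\delta$, so in Sections \ref{secgeneral}--\ref{seclemma} we assume that $G$ is torsion-free. Fix $o\in\Hy$. For $\xi\in\partial\Hy$, let $\xi_t$ be the point of the ray $[o,\xi)$ at distance $t$ from $o$.

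Fix an even integer $N\geq d+3$. We regard $\Hy$ as a totally geodesic subspace of $\Hy^{N+1}$, on which $G$ acts by Poincar\'e extension. The orbit $Go$ is uniformly separated and $\Hy$ has volume growth rate $d<N$, so
\begin{equation}\label{schur}
\sup_{z\in\Hy}\sum_{p\in Go}e^{-N\dist(p,z)}<\infty.
\end{equation}

For smooth functions on $S^N=\partial\Hy^{N+1}$, written in stereographic coordinates, let
\[
\langle u,u'\rangle=c_N\int_{\R^N}u\,(-\Delta)^{N/2}u'.
\]
It is classical that this form is M\"obius invariant and positive definite modulo constants, and that its inverse is the logarithmic kernel (see e.g.\ \cite{Beckner}). Let $\BB$ be the completion of $C^\infty(S^N)/\R$. The last assertion means that a smooth signed measure $\tau$ of total mass zero defines a bounded functional on $\BB$, and hence a vector $\tau\in\BB$, with
\begin{equation}\label{logenergy}
\|\tau\|_\BB^2=c_N'\iint\log\frac1{|\zeta-\eta|}\,d\tau(\zeta)\,d\tau(\eta).
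\end{equation}

Let $\omega_z$ be the visual probability measure on $S^N$ seen from $z\in\Hy^{N+1}$. For $u\in\BB$ put $\widehat u(z)=\langle u,\omega_z-\omega_o\rangle$; this is the Poisson integral of $u$, up to a constant. We write $|d\widehat u|$ for the hyperbolic norm of its differential. The logarithm of the Poisson kernel has gradient of norm $N$, so for smooth $u$ and $c\in\R$,
\begin{equation}\label{poisson}
|d\widehat u|(z)\leq N\int|u-c|\,d\omega_z.
\end{equation}
For a unit tangent vector $v$ at a point $x$, define $\psi_v\in\BB$ by $\langle u,\psi_v\rangle=d\widehat u(v)$. Then $g\psi_v=\psi_{gv}$ for every isometry $g$. In the ball model centered at $x$ the inner product is diagonal on spherical harmonics, so $\psi_v$ is a fixed positive multiple of the linear function $\zeta\mapsto\zeta\cdot v$. We choose $c_N$ so that $\|\psi_v\|_\BB=1$. Since $\psi_v$ is Lipschitz in this model, \eqref{poisson} gives
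\begin{equation}\label{decay}
|d\widehat\psi_v|(z)\lesssim e^{-\dist(x,z)}.
\end{equation}
We write $\psi_{\xi,t}$ for $\psi_v$ when $v$ is the unit vector at $\xi_t$ pointing to $\xi$.

Given a probability measure $\sigma$ on $\LS$, define
\begin{align*}
D_t(u)&=\sum_{g\in G}\int|d\widehat u|^2(g\xi_t)\,d\sigma(\xi)\in[0,\infty],\\
e_t(\eta)&=\inf_{u\in\BB}\big(\|u-\psi_{\eta,t}\|_\BB^2+D_t(u)\big).
\end{align*}
The function $e_t$ is upper semicontinuous, and taking $u=0$ shows that $e_t\leq1$.

\begin{theorem}\label{thmgeneral}
If $G$ is finitely generated, then there exists $c>0$ such that $\int e_t\,d\sigma\geq c$ for every probability measure $\sigma$ on $\LS$ and every $t\geq2$.
\end{theorem}

\begin{proof}
Let $s_1,\dots,s_r$ generate $G$. Let $\BB_0$ be the closed $G$-invariant subspace generated by the $r$ vectors $\omega_{s_io}-\omega_o$, and let $P$ be the orthogonal projection onto $\BB_0$. By telescoping, $\omega_p-\omega_q\in\BB_0$ for all $p,q\in Go$.

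{\bf Step 1: There is $c_1>0$ with $\|P\psi_{\xi,t}\|_\BB\geq c_1$ for all $\xi\in\LS$ and $t\geq2$.}
Use the ball model centered at $\xi_t$, so that $o\cdot\xi=-\tanh(t/2)<-3/4$. Since $\xi$ is a limit point, a path in the Cayley graph gives orbit points $o=z_0,z_1,\dots,z_m$ with $z_m\cdot\xi>3/4$ and $\dist(z_i,z_{i+1})\lesssim1$. Hence $|z_{i\pm1}-z_i|\lesssim1-|z_i|$.

For $a\in[1/4,3/4]$, let $z^+(a)$ be the first $z_i$ with $z_i\cdot\xi\geq a$, and let $z^-(a)$ be the last $z_i$ with $z_i\cdot\xi\leq-a$. Then $|z^\pm(a)\cdot\xi\mp a|\lesssim1-|z^\pm(a)|$, and therefore
\begin{equation}\label{spread}
|\eta\cdot\xi\mp a|\lesssim|\eta-z^\pm(a)|\qquad(\eta\in S^N).
\end{equation}
The measures $\nu^\pm=2\int_{1/4}^{3/4}\omega_{z^\pm(a)}\,da$ are convex combinations of the $\omega_{z_i}$, so $\tau=\nu^+-\nu^-$ lies in $\BB_0$.

If $\gamma$ is an isometry of the ball sending $z$ to $0$, then for $\zeta,\eta\in S^N$,
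\[
|\gamma\zeta-\gamma\eta|=\frac{(1-|z|^2)|\zeta-\eta|}{|z-\zeta|\,|z-\eta|}\leq\frac{2|\zeta-\eta|}{|z-\eta|}.
\]
As $\gamma$ carries $\omega_z$ to $\omega_0$, it follows that
\[
\int\log\frac1{|\zeta-\eta|}\,d\omega_z(\zeta)\leq\log\frac1{|z-\eta|}+C.
\]
By \eqref{spread} and integration in $a$, the logarithmic potentials of $\nu^\pm$ are uniformly bounded above. They are also at least $-\log2$. So $\|\tau\|_\BB\lesssim1$ by \eqref{logenergy}.

For $|z|\geq1/4$, the Euclidean barycenter of $\omega_z$ is a multiple of $z$ by a factor $\gtrsim1$. Thus $\int\zeta\cdot\xi\,d\tau(\zeta)\gtrsim1$, that is, $\langle\psi_{\xi,t},\tau\rangle\gtrsim1$. This completes Step 1.

{\bf Step 2: Counting dimensions.}
Let $G$ act on $L^2(\sigma)\otimes\ell^2(G)$ by left translation in the second factor, and let $(f_i)$ be an orthonormal basis of $L^2(\sigma)$. The von Neumann dimension of a closed invariant subspace with orthogonal projection $\Pi$ is $\sum_i\|\Pi(f_i\otimes\mathbf 1_{\mathrm{id}})\|^2$. We need only the standard fact that \emph{a closed invariant subspace generated by $r$ vectors has dimension at most $r$}; see \cite[Chapter 1]{Luck} for background.

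Abbreviate $\psi_\xi=\psi_{\xi,t}$, and let
\[
(Tu)(\xi,g)=\langle u,g\psi_\xi\rangle,
\]
with domain the set of $u\in\BB$ for which $Tu\in L^2(\sigma)\otimes\ell^2(G)$. The operator $T$ is closed and $G$-equivariant, and $\|Tu\|^2\leq D_t(u)$. Let $\lambda=\min(1,c_1^2/(4r))$. On the closure of the domain of $T$, let $E$ be the spectral projection of $T^*T$ for $[0,\lambda]$; extend it by zero on the orthogonal complement. Then $E$ commutes with $G$, we have $\|TE\|^2\leq\lambda$, and $\|u-Eu\|_\BB^2\leq\lambda^{-1}D_t(u)$ for all $u\in\BB$. The last inequality gives
\begin{equation}\label{cutoff}
\|\psi_\xi-E\psi_\xi\|_\BB^2\leq2\lambda^{-1}e_t(\xi).
\end{equation}

The operator $A=TEP$ is bounded and equivariant, so the closure of its range is generated by $r$ vectors. Let $\Pi$ be the projection onto this closure. Since $A^*(f\otimes\mathbf 1_{\mathrm{id}})=\int f(\xi)PE\psi_\xi\,d\sigma(\xi)$ and $A^*=A^*\Pi$, Parseval's identity yields
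\[
\int\|PE\psi_\xi\|_\BB^2\,d\sigma(\xi)=\sum_i\|A^*\Pi(f_i\otimes\mathbf 1_{\mathrm{id}})\|_\BB^2\leq\lambda r\leq c_1^2/4.
\]
By Step 1, $c_1\leq\|PE\psi_\xi\|_\BB+\|\psi_\xi-E\psi_\xi\|_\BB$. Taking norms in $L^2(\sigma)$ and using \eqref{cutoff}, we get $\int e_t\,d\sigma\geq\lambda c_1^2/8$.
\end{proof}

We prove Theorem \ref{thm1} separately for groups of convergence type and of divergence type, that is, according to whether $\sum_{g\in G}e^{-\delta\dist(o,go)}$ is finite or infinite. The second case depends on a lemma whose proof is postponed to Section \ref{seclemma}.

\section{Proof of Theorem \ref{thm1} (convergence type)}\label{secconv}

The following preparations apply to both types. Suppose that $\delta\leq2$ and $\scrH^\delta(\LS\setminus\RLS)>0$. By Frostman's lemma \cite[Theorem 8.8]{Mattila}, there is a probability measure $\sigma$ on $\LS\setminus\RLS$ with
\begin{equation}\label{frostman}
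\sigma(B(\eta,h))\lesssim h^\delta
\end{equation}
for all balls. Here we use the ball model centered at $o$. Since $\delta>0$, the measure $\sigma$ has no atoms. We will show that $\int e_t\,d\sigma\to0$, contradicting Theorem \ref{thmgeneral}.

For any finite measure $m$ on the sphere, a decomposition into dyadic annuli gives
\begin{equation}\label{annuli}
\int\frac{h^\delta}{(h+|\xi-\eta|)^{2\delta}}\,dm(\xi)\lesssim\sum_{j\geq0}2^{-j\delta}\,\frac{m(B(\eta,2^jh))}{(2^jh)^\delta}.
\end{equation}
If $z\in[o,\eta)$ and $h=e^{-t}$, then $e^{-\dist(\xi_t,z)}\lesssim e^{-\dist(o,z)}\,h/(h+|\xi-\eta|)^2$. So \eqref{frostman} and \eqref{annuli} imply that
\begin{equation}\label{average}
\int e^{-\delta\dist(\xi_t,z)}\,d\sigma(\xi)\lesssim e^{-\delta\dist(o,z)}\qquad(z\in\Hy,\ t\geq0).
\end{equation}
Let
\[
I_t(g)=\iint e^{-\delta\dist(\eta_t,g\xi_t)}\,d\sigma(\eta)\,d\sigma(\xi).
\]
Then
\begin{equation}\label{Itg}
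I_t(g)\lesssim e^{-\delta\dist(o,go)},\qquad\lim_{t\to\infty}I_t(g)=0.
\end{equation}
The first assertion follows from two applications of \eqref{average}. The second holds because $\dist(\eta_t,g\xi_t)\to\infty$ unless $\eta=g\xi$.

Now suppose that $G$ is of convergence type. Take $u=\psi_{\eta,t}$ in the definition of $e_t(\eta)$. By \eqref{decay} and the inequality $\delta\leq2$,
\[
\int e_t\,d\sigma\lesssim\sum_{g\in G}\iint e^{-2\dist(\eta_t,g\xi_t)}\,d\sigma(\eta)\,d\sigma(\xi)\leq\sum_{g\in G}I_t(g).
\]
This tends to zero by \eqref{Itg} and dominated convergence.\qed

\section{Proof of Theorem \ref{thm1} (divergence type)}\label{secdiv}

The Poincar\'e series now diverges, but it converges when restricted to geodesics that return to the orbit a bounded number of times. (Such series also appear in the definition of entropy at infinity \cite{ST}.) We will perturb $\psi_{\eta,t}$ so that only these geodesics matter.

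Let $(\mu_z)_{z\in\Hy^{N+1}}$ be a Patterson--Sullivan density. Thus the $\mu_z$ are finite measures with support $\LS$, satisfying $g_*\mu_z=\mu_{gz}$ and $d\mu_z/d\mu_y=(d\omega_z/d\omega_y)^{\delta/N}$. We use two results of Sullivan (see \cite{Sullivan79,Nicholls}):
\begin{itemize}
\item There is $R_1>0$ such that for all $p\in Go$, the \emph{shadow} $\{\zeta:\dist(p,[o,\zeta))\leq R_1\}$ has $\mu_o$-measure $\gtrsim e^{-\delta\dist(o,p)}$.
\item Since $G$ is of divergence type, $\mu_o(\LS\setminus\RLS)=0$.
\end{itemize}
Call $G$ \emph{round} if $\delta=2$, the set $\LS$ is a generalized $2$-sphere, and $\mu_o$ is equivalent to area on $\LS$. In that case the second result already proves the theorem, so assume that $G$ is not round.

For a segment or ray $I$, let $n_s(I)$ be the number of orbit points within distance $s$ of $I$. Fix $R=2R_1+2$, and put
\[
F_M(y,z)=\begin{cases}e^{-\delta\dist(y,z)}&\text{if }n_R([y,z])\leq M,\\0&\text{otherwise.}\end{cases}
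\]

\begin{lemma}\label{lemflat}
Suppose that $\delta\leq2$ and that $G$ is not round. Then there exists $M_0$ with the following property. For every $x\in\Hy$ and every unit vector $v$ tangent to $\Hy$ at $x$, there are $u\in\BB$ and numbers $\beta_p\geq0$ $(p\in Go)$ such that
\begin{gather}
\|u-\psi_v\|_\BB^2+\sum_p\beta_p^2\lesssim\|\mu_x\|,\label{flat1}\\
|d\widehat u|^2(z)\lesssim F_{M_0}(x,z)+\sum_p\beta_p^2\big(F_{M_0}(p,z)+e^{-N\dist(p,z)}\big)\qquad(z\in\Hy).\label{flat2}
\end{gather}
\end{lemma}

Let $\sigma$ be as in Section \ref{secconv}. For $\xi\notin\RLS$ we have $n_R([o,\xi))<\infty$. After restricting and renormalizing $\sigma$, we may therefore fix $M\geq M_0$ with $n_R([o,\xi))\leq M$ for $\sigma$-a.e.\ $\xi$.

{\bf Step 1: The restricted series converges.}
Let $G_*=\{g\in G:n_{2R_1}([o,go])\leq3M\}$. Suppose that a ray from $o$ passes within $R_1$ of $m$ points $g_1o,\dots,g_mo$, in this order, with $g_i\in G_*$. By convexity of the distance function, all of them lie within $2R_1$ of $[o,g_mo]$, so $m\leq3M$. Thus the shadows of the points of $G_*o$ have bounded multiplicity, and
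\begin{equation}\label{restricted}
\sum_{g\in G_*}e^{-\delta\dist(o,go)}<\infty.
\end{equation}
Each side of a hyperbolic quadrilateral lies within distance $2$ of the union of the other three. Hence, for $\sigma$-a.e.\ $\xi$ and $\eta$, both $F_M(\eta_t,g\xi_t)$ and $F_M(o,g\xi_t)$ vanish unless $g\in G_*$. Combining \eqref{restricted} with \eqref{Itg} and \eqref{average} gives
\begin{gather}
\sum_{g\in G}\iint F_M(\eta_t,g\xi_t)\,d\sigma(\eta)\,d\sigma(\xi)\leq\sum_{g\in G_*}I_t(g)\longrightarrow0,\label{free1}\\
\sum_{g\in G}\int F_M(p,g\xi_t)\,d\sigma(\xi)\lesssim1\qquad(p\in Go).\label{free2}
\end{gather}
In \eqref{free2} we used that the left-hand side is independent of $p$.

{\bf Step 2: The mass of $\mu_{\eta_t}$ tends to zero.}
Since $\mu_o(\LS\setminus\RLS)=0$, the density theorem \cite[Theorem 6.9]{Mattila} shows that $h^{-\delta}\mu_o(B(\eta,h))\to0$ as $h\to0$ for $\scrH^\delta$-a.e.\ $\eta\in\LS\setminus\RLS$. By \eqref{frostman}, this holds for $\sigma$-a.e.\ $\eta$. Now $\|\mu_{\eta_t}\|$ is comparable to the left-hand side of \eqref{annuli} with $m=\mu_o$ and $h=e^{-t}$. So $\|\mu_{\eta_t}\|\to0$ for $\sigma$-a.e.\ $\eta$.

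{\bf Step 3: Conclusion.}
Apply Lemma \ref{lemflat} to $\psi_{\eta,t}$, and insert \eqref{flat2} into the definition of $D_t(u)$. By \eqref{free2}, \eqref{schur}, and \eqref{flat1},
\[
e_t(\eta)\lesssim\|\mu_{\eta_t}\|+\sum_{g\in G}\int F_M(\eta_t,g\xi_t)\,d\sigma(\xi).
\]
By Step 2 and \eqref{free1}, $e_t\to0$ in $\sigma$-measure. As $e_t\leq1$, we get $\int e_t\,d\sigma\to0$, contradicting Theorem \ref{thmgeneral}.\qed

\section{Proof of Lemma \ref{lemflat} (Flattening along the orbit)}\label{seclemma}

We write points of the upper half-space $\R^N\times(0,\infty)$ as $z=(\bar z,h_z)$, so that
\begin{equation}\label{distance}
e^{-\dist(y,z)}\asymp\frac{h_yh_z}{h_y^2+h_z^2+|\bar y-\bar z|^2},\qquad
d\omega_z(\zeta)=C\Big(\frac{h_z}{h_z^2+|\zeta-\bar z|^2}\Big)^Nd\zeta.
\end{equation}
The symbol $\nabla$ denotes Euclidean differentiation on $\R^N$.

{\bf Step 1: Correctors.}
Let $\kappa$ range over the compact set of isometries from $\Hy^{N+1}$ onto the upper half-space which send $o$ to $(0,1)$. The Radon measures
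\[
d\mu^\kappa(\zeta)=(1+|\zeta|^2)^\delta\,d(\kappa_*\mu_o)(\zeta)
\]
on $\R^N$ depend continuously on $\kappa$ in the vague topology.

\begin{claim}\label{claimcorrector}
If $\delta=2$, then there are smooth maps $\Phi^\kappa:\R^N\to\R^N$, with uniformly bounded supports and $C^N$ norms, such that $\int\nabla\Phi^\kappa\,d\mu^\kappa$ is the identity matrix.
\end{claim}

\begin{proof}
A map that works for one $\kappa$ works for all nearby ones after composition with a matrix close to the identity. By compactness it therefore suffices to treat a single $\kappa$, and to show that the vectors $\int\nabla\phi\,d\mu^\kappa$, $\phi\in C_c^\infty(\R^N)$, span $\R^N$.

If they do not, then $\mu^\kappa$ is invariant under a one-parameter group $U$ of translations. Let $H$ be the identity component of the closed group of isometries of $\Hy^{N+1}$ preserving the density $(\mu_z)$. Then $H$ contains $U$ and is normalized by $G$. It has no fixed point in $\Hy^{N+1}\cup S^N$: such a point would be the unique fixed point of $U$, and would then be fixed by $G$. By \cite[\S4.4]{ChenGreenberg}, a connected Lie group of isometries without such a fixed point preserves a totally geodesic subspace $Y$ of dimension $j+1\geq2$, acts on it as the identity component of $\Isom(Y)$, and has limit set $\partial Y$.

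The sphere $\partial Y$ is $G$-invariant, so it contains $\LS$. By $H$-invariance, the measures $\mu_z$ $(z\in Y)$ are a fixed multiple of the visual measures on $\partial Y$. These form a density of dimension $j$, so $j=2$ and $G$ is round, a contradiction.
\end{proof}

Since $\mu_o$ is not a point mass, we can fix $\rho\geq\sinh(R+1)$ so large that
\[
\mu^\kappa(B(0,\rho))\asymp\mu^\kappa(B(0,5\rho))\asymp1
\]
uniformly in $\kappa$. If $\delta=2$, we also require that $B(0,\rho)$ contain the supports of the $\Phi^\kappa$. If $\delta<2$, we set $\Phi^\kappa=0$.

{\bf Step 2: Coordinates.}
Given $x$ and $v$, choose half-space coordinates in which $x=(0,1)$ and $\Hy$ is the unit hemisphere over $S^d\subset\R^{d+1}\subset\R^N$. Then $h_z=1/\cosh\dist(x,z)$ for $z\in\Hy$. The function $\psi=\psi_v$ is a fixed multiple of $\zeta\cdot v/(1+|\zeta|^2)$, so its first two derivatives are bounded. Put $\mu=2^\delta\mu_x$.

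For $p=go$, let $S_p(\zeta)=(\zeta-\bar p)/h_p$. The isometry $\kappa=S_p\circ g$ sends $o$ to $(0,1)$, and the transformation rule for the density gives $\mu^\kappa=h_p^{-\delta}(S_p)_*\mu$. Define
\[
B_p=B(\bar p,\rho h_p),\qquad\Phi_p=h_p\,\Phi^\kappa\circ S_p.
\]
Then $\mu(B_p)\asymp\mu(5B_p)\asymp h_p^\delta$, the map $\Phi_p$ is supported in $B_p$, and $|\nabla^j\Phi_p|\lesssim h_p^{1-j}$ for $0\leq j\leq N$. If $\delta=2$, then $\int\nabla\Phi_p\,d\mu=h_p^2I$.

Let $O_i=\{p\in Go:2^{-i-1}<h_p\leq2^{-i}\}$ for $i\geq0$. These sets are finite. As the orbit is uniformly separated, the balls $5B_p$ $(p\in O_i)$ have bounded multiplicity. Consequently
\begin{equation}\label{packing}
\sum_{p\in O_i}h_p^\delta\lesssim\|\mu\|,\qquad\sum_{p\in O_i,\ B_p\subset5B_q}h_p^\delta\lesssim h_q^\delta\quad(q\in Go).
\end{equation}
All constants here are independent of $x$ and $v$.

{\bf Step 3: Construction of $u$.}
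Enumerate the orbit by nonincreasing height, and write $q\prec p$ if $q$ comes before $p$. Write $q\to p$ if $q\preceq p$ and $2B_q\cap2B_p\neq\emptyset$; then $B_p\subset5B_q$. Let $\epsilon>0$ be a small constant if $\delta=2$, and let $\epsilon=0$ if $\delta<2$. Define recursively
\[
u_p=\psi-\sum_{q\prec p}f_q,\qquad a_p=\nabla u_p(\bar p),\qquad f_p=\epsilon\,a_p\cdot\Phi_p,
\]
and put
\[
b_p=h_p+\epsilon\sum_{q\to p}|a_q|\frac{h_p}{h_q},\qquad\beta_p=(|a_p|+b_p)h_p.
\]
On $2B_p$ we have $|\nabla^2u_p|\lesssim b_p/h_p$, and so
\begin{equation}\label{osc}
|\nabla u_p-a_p|\lesssim b_p\quad\text{on }2B_p.
\end{equation}

We claim that $\sum_p\beta_p^2\lesssim\|\mu\|$. If $\delta<2$, then $\beta_p\lesssim h_p$ and the claim follows from \eqref{packing}. Suppose that $\delta=2$, and let $\sum'$ denote summation over a finite initial segment of the enumeration. Bounded multiplicity gives $\sum_{q\to p}h_p/h_q\lesssim1$. Hence, by the Cauchy--Schwarz inequality and \eqref{packing},
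\begin{equation}\label{errors}
\sideset{}{'}\sum_pb_p^2h_p^2
\lesssim\sum_ph_p^4+\epsilon^2\sideset{}{'}\sum_q|a_q|^2\sum_{p:\,q\to p}\frac{h_p^3}{h_q}
\lesssim\|\mu\|+\epsilon^2\sideset{}{'}\sum_q|a_q|^2h_q^2.
\end{equation}
Next, $\int a_p\cdot\nabla f_p\,d\mu=\epsilon|a_p|^2h_p^2$. Using \eqref{osc} and $\epsilon|a_p|\leq b_p$, we find that
\begin{align*}
\int|\nabla(u_p-f_p)|^2\,d\mu-\int|\nabla u_p|^2\,d\mu
&\leq-2\epsilon|a_p|^2h_p^2+C\epsilon|a_p|b_ph_p^2\\
&\leq-\epsilon|a_p|^2h_p^2+C^2\epsilon b_p^2h_p^2.
\end{align*}
The left-hand sides telescope, and $\int|\nabla\psi|^2\,d\mu\lesssim\|\mu\|$. Together with \eqref{errors} this gives
\[
\epsilon\sideset{}{'}\sum_p|a_p|^2h_p^2\leq C'\|\mu\|+C'\epsilon^3\sideset{}{'}\sum_p|a_p|^2h_p^2,
\]
where $C'$ is independent of $\epsilon\in(0,1)$. Fix $\epsilon$ with $C'\epsilon^2\leq1/2$. Then $\sum_p|a_p|^2h_p^2\lesssim\|\mu\|$, and the claim follows from \eqref{errors}.

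We have $|\nabla^jf_p|\lesssim\beta_ph_p^{-j}$ for $0\leq j\leq N$. The product $\langle f_p,f_q\rangle$ vanishes unless $B_p$ meets $B_q$. If they meet and $h_p\leq h_q$, then
\[
|\langle f_p,f_q\rangle|\lesssim\int|f_p|\,|\Delta^{N/2}f_q|\lesssim\beta_p\beta_q(h_p/h_q)^N\asymp\beta_p\beta_qe^{-N\dist(p,q)}.
\]
By \eqref{schur} and Schur's test, $\sum_pf_p$ converges in $\BB$, with squared norm $\lesssim\sum_p\beta_p^2$. So $u=\psi-\sum_pf_p$ satisfies \eqref{flat1}.

{\bf Step 4: The pointwise estimate.}
Fix $z\in\Hy$. Say that $q\in Go$ is \emph{above} $z$ if $h_q\geq h_z$ and $\bar z\in2B_q$. If $q$ is not above $z$, then \eqref{poisson} and \eqref{distance} give
\[
|d\widehat f_q|(z)\lesssim\beta_q\,\omega_z(B_q)\lesssim\beta_qe^{-N\dist(q,z)}.
\]
By \eqref{schur}, the square of the sum of these terms is $\lesssim\sum_q\beta_q^2e^{-N\dist(q,z)}$.

It remains to treat the finite sum $f=\psi-\sum_{q\text{ above }z}f_q$. Since $N>2$, the Poisson kernel has a finite second moment, so \eqref{poisson} and Taylor's formula give
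\[
|d\widehat f|(z)\lesssim h_z|\nabla f(\bar z)|+h_z^2\sup|\nabla^2f|.
\]
Suppose that some orbit point is above $z$, and let $p$ be the last one. Every $q$ above $z$ satisfies $q\to p$, so $\sup|\nabla^2f|\lesssim b_p/h_p$. If $q\prec p$ is not above $z$, then $f_q$ vanishes near $\bar z$. Hence $f=u_p-f_p$ near $\bar z$, and $|\nabla f(\bar z)|\lesssim|a_p|+b_p$ by \eqref{osc}. Therefore
\[
|d\widehat f|^2(z)\lesssim\beta_p^2(h_z/h_p)^2\asymp\beta_p^2e^{-2\dist(p,z)}\leq\beta_p^2e^{-\delta\dist(p,z)}.
\]
If no orbit point is above $z$, put $p=x$; then $|d\widehat f|^2(z)\lesssim e^{-\delta\dist(x,z)}$ by \eqref{decay}.

To obtain \eqref{flat2} we must bound $n_R([p,z])$ in both cases. The point $p'=(\bar z,h_p)$ is at bounded distance from $p$. An orbit point $q$ within $R$ of $[p,z]$ is within $R+1$ of $[p,p']\cup[p',z]$. Suppose that it is within $R+1$ of a point of the vertical segment $[p',z]$ which is more than $R+1$ from both ends. Then $h_z<h_q<h_p$ and $|\bar q-\bar z|\leq\sinh(R+1)h_q$. So $q$ is above $z$, contrary to the choice of $p$. Thus every such $q$ is at bounded distance from $p$ or from $z$, and their number is at most a constant $M_0$.\qed

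\section{Proof of Theorem \ref{thm3} (Counterexamples)}

The following proposition is proved in the appendix.

\begin{proposition}\label{propfiber}
For every $n\geq4$, some torsion-free lattice in $\Isom(\Hy^n)$ maps onto $\Z^3$ with finitely generated kernel.
\end{proposition}

Let $G_0$ be such a kernel for $n=k+1$, acting on the unit ball of $\R^{k+1}$. It is a nontrivial normal subgroup of a lattice, so its limit set is the unit sphere $S$. Its Poincar\'e exponent is $k$, because the quotient $\Z^3$ is amenable \cite{Roblin}. The manifold $\Hy^n/G_0$ contains a $\Z^3$-cover of a compact manifold with boundary. That cover carries a flow to infinity of finite energy, so $\Hy^n/G_0$ is transient \cite{LS}. Equivalently \cite{Nicholls},
\begin{equation}\label{transient}
\sum_{g\in G_0}e^{-k\dist(0,g0)}<\infty.
\end{equation}

Choose $r_0<1/2$ such that the $G_0$-translates of $B=B(0,r_0)$ have disjoint closures, and let $D=\{r_0\leq|x|\leq1\}$. For $0<\epsilon<r_0$ let $\iota(x)=\epsilon^2x/|x|^2$. The group $G=\langle G_0,\iota\rangle$ is finitely generated, and it is discrete by Klein's combination theorem. For $g\in G_0\setminus\{\mathrm{id}\}$ the map $\phi_g=g\circ\iota$ sends $D$ into $g(B)\subset D$, with Lipschitz constant $\lesssim\epsilon^2e^{-\dist(0,g0)}$. By \eqref{transient} we can fix $\epsilon$ so that
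\[
\theta=\sum_{g\neq\mathrm{id}}\Lip(\phi_g|_D)^k<1.
\]

Let $A$ be the closure of the union of the spheres $\phi_w(S)$, where $\phi_w$ runs over all finite compositions of the $\phi_g$, including the empty one. The balls $g(B)$ accumulate only on $S$, so
\begin{equation}\label{selfsimilar}
A=S\cup\bigcup_{g\neq\mathrm{id}}\phi_g(A).
\end{equation}
Thus the closed set $A\cup\iota(A)=S\cup\bigcup_{g\in G_0}g\iota(A)$ is invariant under both $\iota$ and $G_0$. It lies in the limit set $\LS$ of $G$, and so equals $\LS$.

The spheres $\phi_w(S)$ have total measure at most $\scrH^k(S)/(1-\theta)$. By \eqref{selfsimilar}, the rest of $A$ is covered, for every $m$, by the sets $\phi_w(D)$ with $w$ of length $m$. The $k$th powers of their diameters sum to at most $2^k\theta^m$, so this remainder is $\scrH^k$-null. Hence $\scrH^k(\LS)<\infty$. Since $S\subset\LS$ and $G_0\leq G$, we get
\[
k\leq\TD(\LS)\leq\HD(\LS)\leq k,\qquad k\leq\delta\leq\HD(\LS).
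\]
Finally, $\LS$ contains the disjoint $k$-spheres $S$ and $\iota(S)$, so it is not a generalized sphere.\qed

\appendix
\section{Lattices that fiber over $\Z^3$}

Call a nonzero homomorphism $\chi$ from a finitely generated group $\Gamma$ to $\R$ \emph{fibered} if both $\chi$ and $-\chi$ lie in the Bieri--Neumann--Strebel invariant. We use the following facts; see \cite{BNS,Strebel} for (F1) and (F2), and \cite[\S3]{MMV} for (F3).
\begin{itemize}
\item[(F1)] Being fibered is an open condition, and it passes to subgroups of finite index. Let $\varphi:\Gamma\to\Q^3$ be a homomorphism which is \emph{good}, meaning that $\lambda\cdot\varphi$ is fibered for all $\lambda\in\R^3\setminus\{0\}$. Then $\varphi(\Gamma)\cong\Z^3$ and $\ker\varphi$ is finitely generated.
\item[(F2)] Let $\Gamma$ act freely on a connected graph with finite quotient. Let $f$ be a function on the vertices with $f(\gamma x)=f(x)+\chi(\gamma)$, where $\chi\neq0$. If $\{f\geq0\}$ and $\{f\leq0\}$ span connected subgraphs, then $\chi$ is fibered.
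\item[(F3)] Let $\Gamma$ act on a connected oriented graph with finite quotient and finitely generated vertex stabilizers. If $\chi$ is fibered on all vertex stabilizers and nonzero on all edge stabilizers, then $\chi$ is fibered.
\end{itemize}
By (F1) and Selberg's lemma, Proposition \ref{propfiber} follows once we find a good homomorphism on some lattice in each dimension.

\begin{proof}[Proof for $n=4$]
We use the method of Jankiewicz, Norin, and Wise \cite{JNW}, which was applied to the $24$-cell in \cite{JNW,BM}. Let $S_0=\{\pm e_1,\dots,\pm e_4\}$. Let $S_1$ and $S_2$ consist of the vectors $\frac12(\pm1,\pm1,\pm1,\pm1)$ with an even and an odd number of minus signs, respectively. Join two points of $S=S_0\cup S_1\cup S_2$ if their inner product is $1/2$. The right-angled Coxeter group $W$ of this graph is the reflection group of the ideal right-angled $24$-cell, a lattice in $\Isom(\Hy^4)$. Indices $j$ are taken modulo $3$.

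Let $\varepsilon_j:W\to\{\pm1\}$ record the parity of the number of letters from $S_j$, and let $\Gamma=\bigcap_j\ker\varepsilon_j$. No two points of $S_j$ are adjacent. So a weight $w:S\to\R$ determines a function $f$ on the Cayley graph of $W$ by
\[
f(\mathrm{id})=0,\qquad f(gs)=f(g)+\varepsilon_j(g)w(s)\quad(s\in S_j),
\]
and $\chi_w=f|_\Gamma$ is a homomorphism. We claim that it is fibered if
\begin{itemize}
\item[$(*)$] for every choice of signs $\varepsilon_j$, the \emph{ascending set} $\bigcup_j\{s\in S_j:\varepsilon_jw(s)>0\}$ is nonempty, is connected, and contains a neighbor of each vertex of weight zero.
\end{itemize}
Indeed, $f$ is then unbounded, so $\chi_w\neq0$. Let $c$ be the least nonzero value of $|w|$, and take a path with endpoints in $\{f\geq0\}$ and minimum $m<0$. Any two higher neighbors $gs,gs'$ of a vertex $g$ at level $m$ can be joined within $\{f\geq m+c\}$, by following squares along a path in the ascending set. An edge $(g,gs_0)$ at level $m$ can be replaced by $(gs,gs_0s)$, where $s$ is an ascending neighbor of $s_0$. This removes level $m$ and adds only vertices of level at least $m+c$. After finitely many repetitions the path lies in $\{f\geq0\}$. The same argument applies to $-f$, and (F2) proves the claim.

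A \emph{halving} of $S_j$ is one of its three partitions into two antipodally symmetric sets of four points. A halving of $S_j$ induces a halving $Y\sqcup Z$ of $S_{j+1}$, and this correspondence is bijective. Up to a symmetry of the graph, $j=0$, the halves are $\{\pm e_1,\pm e_2\}$ and $\{\pm e_3,\pm e_4\}$, and
\[
Y=\{x\in S_1:x_1=x_2\}=\{x\in S_1:x_3=x_4\}.
\]
A \emph{connecting triple} consists of an antipodal pair from one of $Y,Z$ and a point from the other. It shows three of the four sign patterns in $(x_1,x_2)$, and likewise in $(x_3,x_4)$. So its union with either half of $S_j$ is connected. Moreover, every vertex outside $S_j$ has a neighbor in each half. Therefore $(*)$ holds whenever, for some $j$, the weight is positive on one half of $S_j$ and negative on the other, and both $\{w>0\}$ and $\{w<0\}$ contain a connecting triple of $S_{j+1}$.

Choose halvings of $S_0,S_1,S_2$ in turn so that none is induced by its predecessor; at the last choice at most two of the three options are excluded. The chosen halving of $S_{j+1}$ then has the form $\{\pm y,\pm z\}\sqcup\{\pm y',\pm z'\}$ with $y,y'\in Y$ and $z,z'\in Z$. Given $\lambda\in\R^3\setminus\{0\}$, assign to $y,-y,z,-z$ the weights
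\[
5\lambda_{j+1}+\lambda_j,\quad5\lambda_{j+1}+2\lambda_j,\quad5\lambda_{j+1}+3\lambda_j,\quad5\lambda_{j+1}+4\lambda_j,
\]
and assign their negatives to $y',-y',z',-z'$. Choose $j$ with $|\lambda_j|$ maximal. Then $w$ is positive on one half of $S_j$ and negative on the other. The four displayed numbers are strictly monotone, so at most one vanishes, and either the first two or the last two are nonzero and of the same sign. This supplies both connecting triples. Hence $\chi_w$ is fibered, and the formula $\lambda\cdot\varphi=\chi_w$ defines a good homomorphism $\varphi$.
\end{proof}

\begin{proof}[Proof for $n=5$]
The homomorphism $\varphi$ just constructed comes from a vector weight $\mathbf w:S\to\Q^3$. Up to conjugacy, each cusp subgroup of $W$ is generated by three pairs $s_j,s_j'\in S_j$, and $\varphi$ takes the values $\pm(\mathbf w(s_j)-\mathbf w(s_j'))$ on the conjugates of $s_js_j'$. Goodness is open, by (F1) and compactness of the unit sphere of $\R^3$. After a small generic rational perturbation of $\mathbf w$, we may therefore assume that $\varphi$ has rank $3$ on every cusp subgroup of $\Gamma$.

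We use the right-angled polytopes $P^4$ and $P^5$ of finite volume (see \cite{PV,RT,IMM}). Sixteen reflected copies of $P^4$ form the ideal $24$-cell. A facet $F$ of $P^5$ is a copy of $P^4$; it is adjacent to ten other facets and shares an ideal vertex with each of the remaining five. Let $W_5$ be the reflection group of $P^5$. The reflections in the ten facets adjacent to $F$ generate a copy $W_4$ of the reflection group of $P^4$. Killing the other generators defines a retraction $\varrho:W_5\to W_4$, and each of those generators $s$ commutes with a cusp subgroup $C_s\leq W_4$.

Replace $\Gamma$ by its normal core in $W_4$, and let $\Gamma'=\varrho^{-1}(\Gamma)$. Form the connected graph with vertices $gW_4$ and with edges $gC_s$ from $gW_4$ to $gsW_4$ $(g\in W_5)$. The retraction maps each vertex stabilizer in $\Gamma'$ isomorphically onto $\Gamma$, and each edge stabilizer onto a cusp subgroup of $\Gamma$. By (F3), $\varphi\circ\varrho$ is good.
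\end{proof}

\begin{proof}[Proof for $n\geq6$]
Consider the form $-\sqrt2x_0^2+x_1^2+\dots+x_n^2$ over $\Z[\sqrt2]$, in which $3$ is prime. The congruence subgroup of level $3$ contains a cocompact lattice $\Gamma$ which is the fundamental group of a compact special cube complex \cite{BHW}. In particular, $\Gamma$ is torsion-free and embeds in a right-angled Artin group \cite{HW08}.

{\bf Step 1: Three graphs.}
For $j=0,1,2$, let $V_j$ be the span over $\Q(\sqrt2)$ of the four timelike vectors $e_0$ and $3e_0+e_i+je_{i+3}$ $(i=1,2,3)$. For each $\gamma$ in a finite generating set of $\Gamma$, replace these vectors one at a time by their $\gamma$-images. This does not change them modulo $3$. We obtain a chain of $4$-dimensional subspaces from $V_j$ to $\gamma V_j$, each of signature $(3,1)$, in which consecutive terms share a subspace of signature $(2,1)$. The $\Gamma$-translates of these chains form a connected oriented graph $X_j$ with finite quotient.

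The vertex stabilizers are closed hyperbolic $3$-manifold groups, quasiconvex in $\Gamma$. The edge stabilizers contain surface groups and so are infinite. For $j\neq j'$, the reductions of $V_j$ and $V_{j'}$ modulo $3$ meet in a line. So a vertex of $X_j$ and a vertex of $X_{j'}$ meet in dimension at most $1$. Their stabilizers intersect trivially, since the axis of a common nontrivial element would span a common plane.

{\bf Step 2: Separating the graphs.}
Fix $j$. Let $H_1,\dots,H_a$ consist of the stabilizer of one vertex from each orbit in $X_j$, together with an infinite cyclic subgroup of the stabilizer of one edge from each orbit. Let $K_1,\dots,K_b$ represent the vertex stabilizers of the other two graphs. All these subgroups are quasiconvex, so they are represented by local isometries of compact cube complexes \cite{HW08}.

As $H_i$ meets every conjugate of $K_l$ trivially, Shepherd's theorem \cite[Theorem 1.7]{Shepherd} gives a finite directly special cover in which all elevations of the two complexes are embedded, and those for $K_l$ have trivial wall projection onto those for $H_i$. These properties persist in further covers, so one cover serves for all $l$. The canonical retraction onto a subcomplex maps the preimage of another subcomplex into its wall projection \cite[\S3]{HW12}. We thus obtain a retraction $\varrho_i$ from a finite index subgroup of $\Gamma$ onto a finite index subgroup of $H_i$, which is trivial on the intersection of its domain with each conjugate of each $K_l$.

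Restrict the $\varrho_i$ to a normal subgroup $\Gamma_0$ of finite index. Let $\pi$ be the product of the maps $\gamma\mapsto\varrho_i(g^{-1}\gamma g)$, over all $i$ and over coset representatives $g$ of $\Gamma_0$. Then $\pi$ is injective on every $\Gamma_0\cap gH_ig^{-1}$ and trivial on every $\Gamma_0\cap gK_lg^{-1}$ $(g\in\Gamma)$. The group $Q=\pi(\Gamma_0)$ embeds in a right-angled Artin group. After shrinking $\Gamma_0$, it is therefore residually finite rationally solvable (RFRS) \cite{AgolRFRS}.

{\bf Step 3: Fibering.}
Kielak's theorem \cite[Theorem 5.2]{Kielak} gives the following. If $Q$ is finitely generated and RFRS, and $C_*$ is a finite $\ell^2$-acyclic complex of finitely generated free $\Q Q$-modules, then there are a finite index subgroup $Q'$ and a homomorphism $\chi:Q'\to\Z$ such that $C_*$ is acyclic over the Novikov rings of $\chi$ and $-\chi$.

The groups $\pi(\Gamma_0\cap gH_ig^{-1})$ fall into finitely many conjugacy classes in $Q$. They are fundamental groups of circles or of closed hyperbolic $3$-manifolds, and hence are $\ell^2$-acyclic \cite{Luck}. Let $C_*$ be the direct sum of the induced cellular chain complexes, one for each class. Over $Q'$, it splits into the complexes induced from the groups $Q'\cap\pi(\Gamma_0\cap gH_ig^{-1})$. The Novikov ring of a subgroup is a direct summand, as a module, of that of $Q'$. So each of these groups has vanishing Novikov homology for $\pm\chi$. By Sikorav's criterion (see \cite[\S3]{Kielak}), $\chi$ is nonzero and fibered on each of them.

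Let $\chi_j=\chi\circ\pi$. On its domain, $\chi_j$ is fibered on the vertex stabilizers of $X_j$, nonzero on the edge stabilizers of $X_j$, and zero on all stabilizers of the other two graphs. Put $\varphi=(\chi_0,\chi_1,\chi_2)$ on the intersection of the three domains. If $\lambda_j\neq0$, then $\lambda\cdot\varphi=\lambda_j\chi_j$ on all stabilizers of $X_j$, so $\lambda\cdot\varphi$ is fibered by (F3). Thus $\varphi$ is good.
\end{proof}

\end{document}
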